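# Balls maximize every radial nonlocal perimeter at fixed perimeter: Maz'ya's problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among subsets of $\mathbb R^n$ with given perimeter, the ball maximizes the average of $|E\setminus(E+t\omega)|$ over directions $\omega$, for every $t>0$ and every $n\ge2$. Hence it maximizes every nonlocal perimeter with a nonnegative radial kernel. For the fractional perimeter this solves a problem of Maz'ya, previously solved only for $n=2,3$. For $n\ge 3$ it also shows that, in the liquid drop model with a radial kernel of finite first moment, balls are minimizers at every mass if and only if that moment is at most critical.

## 1. Introduction

Throughout, $n\ge2$, and $E\subset\mathbb R^n$ has finite positive volume $|E|$ and finite perimeter $P(E)$. For $K\ge0$ with $\int_{\mathbb R^n}\min(1,|x|)K(|x|)\,dx<\infty$, put
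$$P_K(E)=\int_E\int_{E^c}K(|x-y|)\,dx\,dy .$$
The kernel $K(t)=t^{-n-s}$, $0<s<1$, gives the fractional perimeter $P_s$. Maz'ya [Maz, Problem 1] asked for the best constant in
$$P_s(E)\le C\,P(E)^{\frac{n-s}{n-1}} .\tag{1}$$
At fixed volume the ball minimizes both sides, so symmetrization does not apply directly.

**Previous results.** Di Castro, Novaga, Ruffini and Valdinoci [DNRV] proved that optimal sets exist and conjectured that they are balls. Alberti, Cozzi, Massaccesi and Mirmina [ACMM] proved local stability of the ball in the related comparison of two fractional perimeters. The case $n=2$ was solved by Frank and Ivanisvili [FI] and, independently for $C^1$ domains, by Lin, Yang, Yang, Yuan and Zhang [LYYYZ]. The case $n=3$ was solved by Fan, Li and Zhang [FLZ] in December 2026. They record $n\ge4$ as open.

**Results.** Write $\langle\cdot\rangle$ for the average over $\omega\in\mathbb S^{n-1}$, and set
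$$L_E(t)=\big\langle\,|E\setminus(E+t\omega)|\,\big\rangle .$$

**Theorem 1.** *Let $B$ be a ball with $P(B)=P(E)$. Then $L_E(t)\le L_B(t)$ for every $t>0$.*

**Theorem 2.** *Let $P(B_R)=P(E)$. For every kernel $K$ as above,*
$$P_K(E)+\big(|B_R|-|E|\big)\int_{|x|>2R}K(|x|)\,dx\ \le\ P_K(B_R).\tag{2}$$
*In particular, for all $n\ge2$ and $0<s<1$ the best constant in (1) is*
$$C_{n,s}=\frac{2^{1-s}\pi^{\frac{n-1}2}\,\Gamma(\frac{3-s}2)}{s(1-s)\,\Gamma(\frac{n+2-s}2)}\ |\mathbb S^{n-1}|^{-\frac{1-s}{n-1}},$$
*and equality holds only for balls, up to null sets.*

The results cited above concern power kernels. To our knowledge Theorem 1 is new in every dimension. Even for $P_s$ in $\mathbb R^3$, (2) improves on [FLZ]. With $v=|E|/|B_R|$, it bounds $1-P_s(E)/P_s(B_R)$ below by $\frac{(1-s)(3-s)}3(1-v)$ instead of $\frac{(1-s)^2(3-s)}{18}(1-v)^2$.

**Corollary 3.** *Let $q=\frac{n-s}{n-1}$. Every $u\in BV(\mathbb R^n)$ satisfies*
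$$\iint\frac{|u(x)-u(y)|^q}{|x-y|^{n+s}}\,dx\,dy\le 2C_{n,s}\,|Du|(\mathbb R^n)^q,$$
*with equality exactly for multiples of indicator functions of balls.*

The next consequence concerns the minimization of $P-P_K$ at fixed volume. For integrable kernels this functional differs from the liquid drop energy $P(E)+\iint_{E\times E}K(|x-y|)$ by a multiple of $|E|$. Let $D$ be the unit ball of $\mathbb R^{n-1}$, and suppose that
$$\gamma:=\frac{|D|}{|\mathbb S^{n-1}|}\int_{\mathbb R^n}|x|\,K(|x|)\,dx<\infty .$$

**Corollary 4.** *Let $n\ge3$. Balls minimize $P-P_K$ at every prescribed volume if and only if $\gamma\le1$. In that case they are the only minimizers, except possibly when $n=3$, $\gamma=1$ and $K$ has bounded support.*

Goldman, Merlet and Pegon [GMP] proved minimality of balls for $\gamma<1$ and large volume, under regularity and decay assumptions on $K$. Cheng, Daneri and Runa [CDR] proved existence of minimizers at all volumes for $\gamma\le1$ and reflection positive kernels.

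We do not address the further conjecture that $(P_s(E)/P_s(B_1))^{1/(n-s)}$ is monotone in $s$ (see [ACMM, FI]).

**Method.** We start from the key device of [GMP], which builds on [Lu, MP]. One slices the local and the nonlocal perimeter along the same lines, compares them line by line, and is left with a problem about shadows. In [GMP] the model set is a half-space. Here it is the ball, and three further steps are needed.

1. For each direction $\omega$ we construct an anisotropic perimeter adapted to the functional $|E\setminus(E+t\omega)|$ (Section 2).
2. We transport the shadow of $E$, counted with multiplicity, onto a disc, as in transport proofs of Sobolev inequalities [CNV]. On each line we pair the boundary points by a cheapest matching for a concave cost, a variant of the minimal connection of [BCL]. Unlike the pairing into chords, this has a cost that is continuous in the line. No reduction to convex sets is needed (Section 3).
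3. The resulting bound is nonlinear in the size of the shadow. We average it over $\omega$ using spherical harmonics (Sections 4 and 5).

Besides the isoperimetric inequality and its equality case, we use three standard facts.

**(F1)** [Mag, Theorem 13.8, Remark 13.13] There are finite unions of simplices $E_k$ with $|E_k\triangle E|\to0$ and $P(E_k)\to P(E)$.

**(F2)** [Br; Mc, Theorem 4.4] Let $N\ge0$ be bounded and compactly supported on $\mathbb R^{n-1}$, with $\int N=|D|$. There is a convex $1$-Lipschitz function $\chi$ on $\mathbb R^{n-1}$ whose gradient pushes $N\,dp$ forward to Lebesgue measure on $D$. Its Alexandrov Hessian has determinant $N$ a.e. on $\{N>0\}$. Its distributional Laplacian is a nonnegative measure that dominates the trace of this Hessian.

**(F3)** (Funk–Hecke; [Gr, §3.4]) Let $\mu$ be a finite measure on $\mathbb S^{n-1}$ and $g\in C[-1,1]$. The degree $l$ spherical harmonic component of $\omega\mapsto\int g(\nu\cdot\omega)\,d\mu(\nu)$ is that of $\mu$ multiplied by $c\int_{-1}^1g(a)y_l(a)(1-a^2)^{\frac{n-3}2}da$. Here $y_l$ is a degree $l$ orthogonal polynomial for this weight, and $c$ does not depend on $g$.

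## 2. The calibration

Put $d=n-1$. Fix $\tau\in(0,1)$, which will be $t/2$, and set
$$r_0=\sqrt{1-\tau^2},\qquad w(a)=(1-a^2)^{\frac{d-2}2},\qquad W=\int_0^\tau w,\qquad W_1=\int_0^1w,\qquad b=\int_0^\tau(1-da^2)\,w .$$
Differentiation in $\tau$ shows that $\tau r_0^d=\int_0^\tau(1-na^2)w$. Hence
$$\tau r_0^d\le b,\qquad nb=d\,\tau r_0^d+W,\qquad \int_0^\tau(1-a^2)^{d/2}\,da=W-b+\tau r_0^d.\tag{3}$$

For $0\le r\le1$ define
$$f(r)=\frac1d\Big(1-\frac{r_0^d}{r^d}\Big)_+,\qquad z(r)=rf(r),\qquad \zeta(r)=\int_r^1\frac{\xi\,z'(\xi)}{\sqrt{1-\xi^2}}\,d\xi ,$$
where $f(0)=0$. The function $f$ is Lipschitz and nondecreasing, and
$$d\,f+rf'=\mathbf 1_{\{r>r_0\}}\quad\text{a.e.}\tag{4}$$
Define $Z$ on $[0,f(1)]$ by $Z(z(\xi))=\zeta(\xi)$ for $r_0\le\xi\le1$. Then $-Z'(z(\xi))=\xi/\sqrt{1-\xi^2}$, so $-Z'$ is positive and increasing.

The mean of $\zeta(|y|)$ over $y\in D$ is $b$. Indeed, integrating by parts and substituting $a=\sqrt{1-r^2}$ gives
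$$d\int_0^1\zeta(r)r^{d-1}dr=\int_{r_0}^1\frac{r^{d+1}z'(r)}{\sqrt{1-r^2}}\,dr=\frac1d\Big(\int_0^\tau(1-a^2)w+(d-1)\tau r_0^d\Big)=b.\tag{5}$$

The anisotropic surface tension is the even function $\psi$ on $[-1,1]$ given, with $r=\sqrt{1-a^2}$, by
$$\psi(a)=r\,z(r)+|a|\,\zeta(r)=\max_{0\le v\le f(1)}\big(v\,r+Z(v)\,|a|\big).\tag{6}$$
The second equality holds because $z(\xi)r+\zeta(\xi)|a|$ has $\xi$-derivative $z'(\xi)\big(r-|a|\xi/\sqrt{1-\xi^2}\big)$, and so is maximal at $\xi=r$.

**Lemma 5.** *We have $\psi\in C^{1,1}[-1,1]$, $\psi(a)\ge b|a|$, $\psi(a)\ge(1-r_0^d)/d$, and*
$$(1-a^2)\psi''-d\,a\psi'+d\,\psi=\mathbf 1_{\{|a|<\tau\}}\quad\text{a.e.}\tag{7}$$

*Proof.* For $a>0$, differentiation gives $\psi'(a)=\zeta(r)-af(r)$ and $\psi''(a)=f'(r)/r$. Thus $\psi'(0+)=0$, and $\psi''$ is bounded and nonnegative. So $\psi\ge\psi(0)=f(1)$. The left side of (7) equals $rf'+d\,f$, so (7) follows from (4). Finally, (6) and (5) give $\psi(a)\ge\zeta(0)|a|\ge b|a|$. ∎

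Define $F:\mathbb R\to\mathbb R$ by $F(0)=0$ and
$$F'(h)=\begin{cases}f(1),&h\le0,\\ f(\sqrt{1-h^2}),&0\le h\le\tau,\\ 0,&h\ge\tau.\end{cases}$$
It is $C^1$, concave and nondecreasing.

**Lemma 6.** *There is a continuous function $e$ on $[0,1]$ such that $\int_De(|y|)\,dy=|D|(b-\tau r_0^d)$ and*
$$\Phi(h,r):=d\,F(h)+Z\big(rF'(h)\big)-\min(h,\tau)\ \ge\ e(r)\qquad\text{for all }h\in\mathbb R,\ r\in[0,1].$$

*Proof.* The function $\Phi$ is continuous. For $h<0$ we have $\partial_h\Phi=d\,f(1)-1<0$, and for $h>\tau$ we have $\partial_h\Phi=0$. For $0<h<\tau$ put $\xi=\sqrt{1-h^2}$. Then $F''(h)=-hf'(\xi)/\xi$, and $d\,F'(h)-1=-\xi f'(\xi)$ by (4). Hence
$$\partial_h\Phi=\frac{hf'(\xi)}{\xi}\Big[-rZ'\big(rf(\xi)\big)-\frac{\xi^2}{h}\Big].$$
The bracket is increasing in $r$ and vanishes at $r=\xi$. So it has the sign of $r-\xi$, which is the sign of $h-\sqrt{1-r^2}$. Therefore $\Phi(h,r)\ge e(r):=\Phi(\sqrt{1-r^2},r)$.

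Now let $H(y)=\sqrt{1-|y|^2}$. Then $F'(H)=f(|y|)$, so
$$e(|y|)=d\,F(H)+\zeta(|y|)-\min(H,\tau).$$
Two integrations by parts and (4) give
$$d\int_DF(H)=-\int_Df(|y|)\,y\cdot\nabla H=\int_{r_0<|y|<1}H=\int_D\min(H,\tau)-|D|\,\tau r_0^d .$$
Together with (5), this gives the integral of $e$. ∎

## 3. The inequality in one direction

Let $E$ be a finite union of $n$-simplices, with outer normal $\nu$. Call $\omega$ *generic* if it is parallel to no facet of these simplices. Almost every $\omega$ is generic. Put
$$A(\omega)=\frac1{2|D|}\int_{\partial E}|\nu\cdot\omega|,\qquad X(\omega)=\frac1{2|D|}\int_{\partial E}\psi(\nu\cdot\omega),\qquad J_E(\omega,\tau')=\frac{|E\triangle(E+2\tau'\omega)|}{4|D|}.$$
Thus $|D|A(\omega)$ is the area of the shadow of $E$ on $\omega^\perp$, counted with multiplicity. Also $L_E(2\tau)=2|D|\langle J_E(\cdot,\tau)\rangle$.

**Proposition 7.** *For every generic $\omega$,*
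$$J_E(\omega,\tau)\le A^{1/d}\,(X-bA)+\tau r_0^d\,A .\tag{8}$$

*Proof.* It suffices to prove that
$$A(\omega)=1\quad\Longrightarrow\quad J_E(\omega,\tau')\le X-b+\tau'r_0^d\quad\text{for all }\tau'>0,\tag{9}$$
where $\psi$, $b$ and $r_0$ are still those defined from $\tau$. Indeed, for general $E$ put $\rho=A^{1/d}$, apply (9) to $E/\rho$ with $\tau'=\tau/\rho$, and multiply by $\rho^{d+1}$.

*Step 1: the cost.* Let $\delta=\tau'-\tau$ and $G(h)=F(h-\delta)-F(-\delta)$ for $h\ge0$. Then $G$ is $C^1$ and concave, with $G(0)=0$ and $0\le G'\le f(1)$. In particular $G$ is subadditive. Concavity of $F$ gives $F(-\delta)\le-\delta f(1)$. By Lemma 6,
$$d\,G(h)+Z\big(rG'(h)\big)-\min(h,\tau')=\Phi(h-\delta,r)-d\,F(-\delta)-\delta\ \ge\ e(r)-\delta r_0^d.\tag{10}$$

*Step 2: matchings on a line.* Let $S\subset\mathbb R$ be a finite union of bounded intervals, considered modulo null sets. Define
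$$\|S\|=\inf\Big\{\sum_jG\big(|I_j|/2\big):\ S=I_1\triangle\cdots\triangle I_k,\ \ I_j\text{ bounded intervals}\Big\}.$$
Clearly $\|S\triangle S'\|\le\|S\|+\|S'\|$ and $\|S\|\le f(1)|S|/2$. Hence
$$\big|\,\|S\|-\|S'\|\,\big|\le\tfrac12f(1)\,|S\triangle S'|.\tag{11}$$

If two intervals in a representation share an endpoint, replace them by their symmetric difference. This is an interval or a null set. The cost does not increase, because $G$ is nondecreasing and subadditive. After finitely many steps all endpoints are distinct, and they are then exactly the endpoints of $S$. Conversely, every pairing of the endpoints of $S$ gives a representation of $S$. So $\|S\|$ is the least cost of a pairing of the endpoints of $S$.

*Step 3: slicing.* Identify $\omega^\perp$ with $\mathbb R^d$. Let $E_p=\{x\in\mathbb R:p+x\omega\in E\}$ and $U(p)=\|E_p\|$. Since $\omega$ is generic, the slice of each simplex has the form $\{\alpha(p)\le x\le\beta(p)\}$ with $\alpha,\beta$ Lipschitz on $\mathbb R^d$. Hence $|E_p\triangle E_{p'}|\le C|p-p'|$. By (11), $U$ is Lipschitz. It is also nonnegative and compactly supported.

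Outside finitely many hyperplanes, $E_p$ has a locally constant number $2N(p)$ of endpoints, and these are locally affine functions $g_i(p)$. The area formula gives $\int N=|D|A=|D|$ and
$$|D|X=\frac12\int\sum_{i=1}^{2N}\sqrt{1+|\nabla g_i|^2}\ \psi\Big(\frac1{\sqrt{1+|\nabla g_i|^2}}\Big)\,dp .\tag{12}$$
By (6), the $i$-th summand is at least $v|\nabla g_i|+Z(v)$ for any $v\in[0,f(1)]$.

At each $p$ choose a cheapest pairing, say the first in a fixed enumeration. Let $h_1,\dots,h_N$ be the half-distances between paired points. If $h_j$ belongs to the pair $(g_i,g_k)$, let $\nabla h_j$ denote the gradient of $|g_i-g_k|/2$. Thus $|\nabla h_j|\le\frac12(|\nabla g_i|+|\nabla g_k|)$.

Near $p$, the cost of this fixed pairing is a $C^1$ function that lies above $U$ and equals $U$ at $p$. Therefore
$$\nabla U=\sum_{j=1}^NG'(h_j)\nabla h_j\quad\text{a.e.}\tag{13}$$
An interval $I$ of length $2h$ satisfies $|I\triangle(I+2\tau')|=4\min(h,\tau')$. Since $E_p$ is the symmetric difference of the paired intervals,
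$$|D|\,J_E(\omega,\tau')\le\int\sum_{j=1}^N\min(h_j,\tau')\,dp.\tag{14}$$

*Step 4: transporting the shadow.* Let $T=\nabla\chi$ be given by (F2) for this $N$. Then $|T|\le1$. We have $N\ge1$ a.e. on $\{U>0\}$. There the trace of the Alexandrov Hessian of $\chi$ is at least $d\,N^{1/d}\ge d$, by the arithmetic–geometric mean inequality. Hence
$$-\int T\cdot\nabla U\ge d\int U.\tag{15}$$

In (12), take $v=|T|G'(h_j)$ for both points of the $j$-th pair. Using (13), (15) and (10) in turn, we obtain
$$\begin{aligned}
|D|X&\ge\int\sum_j\Big[|T|\,G'(h_j)\,|\nabla h_j|+Z\big(|T|G'(h_j)\big)\Big]\\
&\ge-\int T\cdot\nabla U+\int\sum_jZ\big(|T|G'(h_j)\big)\\
&\ge\int\sum_j\Big[d\,G(h_j)+Z\big(|T|G'(h_j)\big)\Big]\\
&\ge\int\sum_j\min(h_j,\tau')+\int N\,\big(e(|T|)-\delta r_0^d\big).
\end{aligned}$$
By (F2) and Lemma 6, the last integral equals $|D|(b-\tau r_0^d-\delta r_0^d)=|D|(b-\tau'r_0^d)$. Together with (14), this proves (9). ∎

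## 4. Averaging over directions

Assume now that $P(E)=P(B_1)=2d|D|W_1$. Let $\mu$ be the image under $\nu$ of surface measure on $\partial E$, divided by $2|D|$. Its mass is $M=d\,W_1$, and
$$A(\omega)=\int|\nu\cdot\omega|\,d\mu,\qquad X(\omega)=\int\psi(\nu\cdot\omega)\,d\mu .$$
Since $\int_0^1aw=1/d$, we have $\langle A\rangle=1$. Expand $A=1+\sum_{l=2,4,\dots}A_l$ in spherical harmonics, and put
$$\sigma^2=\langle(A-1)^2\rangle=\sum_{l\ge2}\langle A_l^2\rangle,\qquad \hat A=\max(1,A).$$

The integrals $I_k=\int_0^{\pi/2}\cos^k$ decrease in $k$ and satisfy $kI_kI_{k-1}=\pi/2$. Since $W_1=I_{d-1}$ and $M=nI_n$, we get
$$M^2\le\frac{\pi n}2,\qquad \frac{\pi}{2d}\le W_1^2\le\frac\pi d .\tag{16}$$

For even $l$, let $\Lambda_l=l(l+d-1)$, and normalize the even polynomial $y_l$ by $y_l(0)=1$. It solves $((1-a^2)wy_l')'+\Lambda_lwy_l=0$. Put
$$u_l=\int_0^\tau y_l\,w .$$
Thus $u_0=W$. Since $y_2=1-na^2$, we also have $u_2=\tau r_0^d$.

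**Lemma 8.** $X=W+\sum_{l=2,4,\dots}u_lA_l$ *in $L^2(\mathbb S^{n-1})$.*

*Proof.* Multiply (7) by $y_lw$ and integrate by parts twice on $[0,1]$. Since $\psi'(0)=y_l'(0)=0$, we get $(d-\Lambda_l)\int_0^1\psi y_lw=u_l$. The function $a\mapsto a$ solves the homogeneous form of (7). For it, the same computation has a boundary term at $0$ and gives $(d-\Lambda_l)\int_0^1ay_lw=1$. Now apply (F3). ∎

**Lemma 9.** $\langle(A-1)^2/\hat A\rangle\ge\sigma^2/\pi$.

*Proof.* Let $Q(\omega)=\frac nM\int(\nu\cdot\omega)^2d\mu$. Then $Q-1$ is a spherical harmonic of degree $2$. For a coordinate $a$ on the sphere,
$$\langle a^2\rangle=\frac1n,\qquad \langle a^4\rangle=\frac3{n(n+2)},\qquad \langle|a|^3\rangle=\frac{2\langle|a|\rangle}{n+1}.$$
So (F3) gives
$$Q-1=\frac{n\langle a^2y_2\rangle}{\langle|a|y_2\rangle/\langle|a|\rangle}\,A_2=\frac{2(n+1)}{n+2}\,A_2,\qquad\text{hence}\qquad\langle(Q-1)^2\rangle\le4\sigma^2 .$$

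Put $c=\pi/2$. Cauchy–Schwarz and (16) give $A^2\le M^2Q/n\le cQ$. Where $A\ge c$, it follows that $A(A-1)\le A^2-c\le c(Q-1)$. Moreover $\hat A\le c+\mathbf 1_{\{A\ge c\}}A^2/(4c)$. Therefore
$$\langle(A-1)^2\hat A\rangle\le c\,\sigma^2+\frac c4\langle(Q-1)^2\rangle\le\pi\sigma^2 .$$
The claim now follows from $\sigma^4\le\langle(A-1)^2\hat A\rangle\,\langle(A-1)^2/\hat A\rangle$. ∎

Define
$$\Theta=b+\frac{d-1}{2d}\Big(\frac{W_1(1-r_0^d)}{\pi}-b\Big).$$
The following estimate is proved in Section 5.

**Lemma 10.** *For every even $l\ge2$, we have $u_l\le\max(b,\Theta)$.*

**Proof of Theorem 1.** By (F1) and scaling, we may assume that $E$ is a finite union of simplices with $P(E)=P(B_1)$. If $t\ge2$, the isoperimetric inequality gives $L_E(t)\le|E|\le|B_1|=L_{B_1}(t)$. So let $t=2\tau$ with $0<\tau<1$.

Put $Y=X-bA$. By Lemma 5, $Y\ge0$ and $X\ge W_1(1-r_0^d)$. Hence $Y/\hat A\ge W_1(1-r_0^d)/\hat A-b$. With Lemma 9, this yields
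$$\frac{d-1}{2d}\Big\langle\frac{(A-1)^2\,Y}{\hat A}\Big\rangle\ge\max(0,\Theta-b)\,\sigma^2.\tag{17}$$

Taylor's formula gives
$$A^{1/d}=1+\frac{A-1}d-\frac{d-1}{d^2}(A-1)^2\int_0^1(1-x)\big(1+x(A-1)\big)^{\frac1d-2}dx .$$
The integral is at least $1/(2\hat A)$. For $A\le1$ this is clear. For $A>1$, lower the exponent to $-3$, which gives exactly $1/(2A)$.

Multiply by $Y\ge0$ and average. Lemma 8, (17) and Lemma 10 give
$$\begin{aligned}
d\,\big(\langle A^{1/d}Y\rangle-\langle Y\rangle\big)&\le\langle(A-1)Y\rangle-\max(0,\Theta-b)\,\sigma^2\\
&=\sum_{l=2,4,\dots}\big(u_l-\max(b,\Theta)\big)\langle A_l^2\rangle\le0 .
\end{aligned}$$
Since $\langle Y\rangle=W-b$, averaging (8) and using (3) gives
$$\frac{L_E(2\tau)}{2|D|}\le W-b+\tau r_0^d=\int_0^\tau(1-a^2)^{d/2}\,da .$$
For a ball, slicing and the layer cake formula give
$$L_{B_R}(t)=\int_{|y|<R}\min\big(2\sqrt{R^2-|y|^2},\,t\big)\,dy=2|D|\int_0^{t/2}(R^2-a^2)_+^{d/2}\,da.\tag{18}$$
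Hence $L_E(2\tau)\le L_{B_1}(2\tau)$. ∎

## 5. Proof of Lemma 10

We use monotone energies in the manner of Sonin and Pólya [Sz, §7.31]. Put $m=d-1$ and $\tau=\sin\varphi$, and regard $u=u_l$ as a function of $\varphi\in[0,\pi/2)$. With $\Lambda=\Lambda_l=l(l+m)$, the equation for $y_l$ gives
$$u=-\frac{(1-\tau^2)^{d/2}\,y_l'(\tau)}{\Lambda},\qquad u''+m\tan\varphi\;u'+\Lambda u=0,\qquad u(0)=0,\quad u'(0)=1.\tag{19}$$
In particular $u_2=\sin\varphi\cos^{m+1}\varphi$. Recall from (3) that $u_2\le b$.

If $m=0$, then $u_l=\sin(l\varphi)/l\le\sin(2\varphi)/2=u_2$ for every even $l\ge2$. For every $m$, the first formula in (19) gives $u_4=u_2\,\big(1-\frac{m+6}3\tau^2\big)\le u_2$. So we may assume $m\ge1$ and $l\ge6$. Then $\Lambda\ge6(m+6)$.

Define $\varphi_1$ by $\tan^2\varphi_1=\theta:=6/m$, and let
$$C_m=(\cos\varphi_1)^{-(m+2)}=(1+\theta)^{1+3/\theta}.$$
We claim that
$$3\pi<C_m<24.\tag{20}$$
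Since $\log(1+\theta)\ge2\theta/(2+\theta)$ and $\theta\le6$, we have $C_m\ge e^{9/4}>9.48>3\pi$. If $m\ge2$, then $\theta\le3$, and $\log(1+\theta)\le\theta/\sqrt{1+\theta}$ gives $C_m\le e^3<24$. Finally $C_1=7^{3/2}<24$.

We show that $u\le u_2$ for $\varphi\le\varphi_1$, and that $u\le\Theta$ for $\varphi\ge\varphi_1$.

*Step 1: $\tan^2\varphi\le2/(m+2)$.* The ratio $S=u/u_2$ is an even polynomial in $\sin\varphi$ with $S(0)=1$. By (19),
$$(kS')'+(\Lambda-\Lambda_2)kS=0,\qquad\text{where }k=\sin^2\varphi\,\cos^{m+2}\varphi .$$
The weight $k$ increases for $\tan^2\varphi\le2/(m+2)$ and decreases afterwards. The energy $S'^2+(\Lambda-\Lambda_2)S^2$ has derivative $-2(k'/k)S'^2$, and $S'(0)=0$. Hence $|S|\le1$ in this range.

*Step 2: $2/(m+2)\le\tan^2\varphi\le6/m$.* The function $V=u\cos^{-m/2}\varphi$ satisfies $V(0)=0$, $V'(0)=1$ and
$$V''+\Omega V=0,\qquad \Omega=\Lambda-\frac m2-\frac{m(m+2)}4\tan^2\varphi .$$
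Since $(V'^2+\Omega V^2)'=\Omega'V^2\le0$, we have $V'^2+\Omega V^2\le1$. On $[0,\varphi_1]$ we have $\Omega\ge4m+33$, so
$$V'^2+4(m+6)V^2\le1\qquad\text{on }[0,\varphi_1].\tag{21}$$
In the present range $k\ge k(\varphi_1)=6/((m+6)C_m)$. Thus $S^2=V^2/k\le C_m/24<1$.

*Step 3: $|u|\le(8\pi m)^{-1/2}$ for $\varphi\ge\varphi_1$.* By (19), $u^2+u'^2/\Lambda$ is nonincreasing. At $\varphi_1$ it equals
$$\cos^m\varphi_1\Big(V^2+\frac{(V'-\beta V)^2}{\Lambda}\Big),\qquad\text{where }\beta=\frac m2\tan\varphi_1,\quad\beta^2=\frac{3m}2\le\frac\Lambda4 .$$
We have $(V'-\beta V)^2\le\frac94V'^2+\frac95\beta^2V^2$. By (21), the expression in parentheses is therefore at most
$$\frac{3}{8(m+6)}V'^2+\frac32V^2\le\frac3{8(m+6)} .$$
Also $\cos^m\varphi_1=(m+6)/(mC_m)$. So for $\varphi\ge\varphi_1$, (20) gives
$$u^2\le\frac3{8mC_m}\le\frac1{8\pi m}.$$

*Step 4: $\Theta\ge(8\pi m)^{-1/2}$ for $\varphi\ge\varphi_1$.* By (3),
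$$\Theta=\frac{\tau r_0^d}2+\frac W{2d}+\frac{mW_1(1-r_0^d)}{2\pi d}.$$
Moreover $W_1-W\le\tau^{-1}\int_\tau^1aw=r_0^d/(d\,\tau)$. Hence
$$\Theta\ge\frac{(m+\pi)W_1}{2\pi d}+r_0^d\Big(\frac\tau2-\frac1{2d^2\tau}-\frac{mW_1}{2\pi d}\Big).$$
Here $\tau^2\ge6/(m+6)\ge1/d$, so $\frac\tau2-\frac1{2d^2\tau}\ge\frac m{2d^{3/2}}$. By the upper bound for $W_1$ in (16), the last parenthesis is nonnegative. The lower bound in (16) then gives
$$\Theta^2\ge\frac{(m+\pi)^2}{8\pi(m+1)^3}\ge\frac1{8\pi m},$$
because $m(m+2)^2\ge(m+1)^3$ for $m\ge1$. ∎

## 6. Consequences

**Proof of Theorem 2.** Polar coordinates give
$$P_K(E)=|\mathbb S^{n-1}|\int_0^\infty L_E(t)\,K(t)\,t^{n-1}\,dt.\tag{22}$$
For $t\le2R$ use Theorem 1. For $t>2R$ use $L_E(t)\le|E|$ and $L_{B_R}(t)=|B_R|$. This proves (2).

The isoperimetric inequality gives $|E|\le|B_R|$, with equality only for balls. Hence $P_s(E)\le P_s(B_R)$, with equality only for balls. Finally, (18) and (22) give
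$$P_s(B_1)=\frac{|\mathbb S^{n-1}|}{s(1-s)}\int_D\big(2\sqrt{1-|y|^2}\big)^{1-s}dy=|\mathbb S^{n-1}|\,\frac{2^{1-s}\pi^{d/2}\,\Gamma(\frac{3-s}2)}{s(1-s)\,\Gamma(\frac{n+2-s}2)} .$$
The value of $C_{n,s}$ follows by scaling. ∎

**Proof of Corollary 3.** This is the standard reduction, due to Maz'ya (see [FLZ]). Let $E_\lambda=\{u>\lambda\}$ for $\lambda>0$ and $E_\lambda=\{u<\lambda\}$ for $\lambda<0$. Then
$$|u(x)-u(y)|=\int_{\mathbb R}|\mathbf 1_{E_\lambda}(x)-\mathbf 1_{E_\lambda}(y)|\,d\lambda .$$
By Minkowski's inequality, Theorem 2 and the coarea formula, the $q$-th root of the double integral is at most
$$\int\big(2P_s(E_\lambda)\big)^{1/q}d\lambda\le(2C_{n,s})^{1/q}\int P(E_\lambda)\,d\lambda=(2C_{n,s})^{1/q}|Du|(\mathbb R^n).$$

If equality holds, almost every non-null $E_\lambda$ is a ball. Since $q>1$, equality in Minkowski's inequality forces the functions $|\mathbf 1_{E_\lambda}(x)-\mathbf 1_{E_\lambda}(y)|$ to be proportional. So these balls coincide, and $u$ is a multiple of the indicator of that ball. The converse is immediate. ∎

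**Proof of Corollary 4.** Write $\mathcal F=P-P_K$. For $d\ge2$, formula (18) gives
$$\partial_RL_{B_R}(t)=2d|D|R\int_0^{\min(t/2,R)}(R^2-a^2)^{\frac{d-2}2}da\le d\,|D|\,R^{d-1}t,$$
with strict inequality if $d\ge3$. By (22), $\partial_RP_K(B_R)\le\gamma\,\partial_RP(B_R)$.

Suppose $\gamma\le1$. Then $R\mapsto\mathcal F(B_R)$ is nondecreasing, and it is strictly increasing if $\gamma<1$ or $n\ge4$. Let $|E|=|B_{R_0}|$ and $P(E)=P(B_R)$. Then $R\ge R_0$, with equality only if $E$ is a ball. By (2),
$$\mathcal F(E)\ge\mathcal F(B_R)+\big(|B_R|-|B_{R_0}|\big)\int_{|x|>2R}K(|x|)\,dx\ge\mathcal F(B_{R_0}).$$
If $R>R_0$, the last inequality is strict when $\gamma<1$, when $n\ge4$, or when $K$ has unbounded essential support.

Suppose $\gamma>1$. By (18), (22) and dominated convergence, $\mathcal F(B_R)/P(B_R)\to1-\gamma<0$ as $R\to\infty$. Two balls of volume $|B_R|/2$, placed far enough apart, have energy $\big(2^{1/n}(1-\gamma)+o(1)\big)P(B_R)$. For large $R$ this is less than $\mathcal F(B_R)$. ∎
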